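\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{dfn}{Definition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{mlem}[dfn]{Main Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\gexp}{\operatorname{gexp}}
\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\done}{\hfill$\square$\medskip}
\title{The Diameter Stability Theorem for Manifolds of Positive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A closed, simply connected Riemannian manifold with sectional curvature $\geq 1$ and radius or diameter $\geq\frac{\pi}{2}$ is a topological sphere or a rank one symmetric space. We go below the threshold $\frac{\pi}{2}$ with no upper curvature bound: if the volume is $\geq v$ and the diameter is $\geq\frac{\pi}{2}-\eps(n,v)$, then the manifold is homeomorphic to the sphere or has the integral cohomology ring of a projective space. Neither alternative can be strengthened to a diffeomorphism. In particular, every exotic $7$-sphere has metrics with sectional curvature $\geq 1$, volume bounded below, radius almost $\frac{\pi}{2}$ and diameter almost $\pi$.
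\end{abstract}

The radius of a compact metric space, $rad\ X=\min_x\max_y dist(x,y)$, is at most its diameter. Extending Berger's theorem on weakly $1/4$-pinched manifolds, Wilhelm proved the

\medskip\noindent
{\bf Radius Rigidity Theorem} ([Wh]){\bf :} {\em A closed, simply connected Riemannian manifold with $sec\geq 1$ and $rad\geq\pi/2$ is homeomorphic to a sphere or isometric to a compact rank one symmetric space.}
\medskip

The same conclusion holds if only $diam\geq\pi/2$. This is due to Grove and Shiohama when the inequality is strict ([GS]), and to Gromoll and Grove in the case of equality ([GG]), apart from one exception that was removed by Wilking ([Wk]).

The results below the threshold that we know of all use an upper curvature bound. Berger ([Be]), Abresch and Meyer ([AM]), and Petersen and Tao ([PT]) treat almost $1/4$-pinched manifolds. The closest to this paper is that of Durumeric ([Du]). He restricts the topology when $1\leq sec\leq K$ and $diam\geq\pi/2-\eps$, where $\eps$ depends on $K$ and, in odd dimensions, on a lower bound for the injectivity radius. Such hypotheses bound the volume from below. We show that the volume bound is all that is needed.

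\medskip\noindent
{\bf Diameter Stability Theorem:} {\em Given $n\geq 2$ and $v>0$, there is an $\eps>0$ with the following property. Let $M$ be a closed, simply connected Riemannian $n$-manifold with $sec\ M\geq 1$, $vol\ M\geq v$, and $diam\ M\geq\pi/2-\eps$. Then either
\begin{description}
\item[(i)] $M$ is homeomorphic to $S^n$, or
\item[(ii)] $M$ has the integral cohomology ring of $CP^m$, $HP^m$ $(m\geq 2)$, or $CaP^2$. In the first case $M$ is homotopy equivalent to $CP^m$.
\end{description}
In particular, this holds if $rad\ M\geq\pi/2-\eps$.}
\medskip

If $M$ is not simply connected, the theorem applies to its universal cover. We will deduce it from a statement about singular spaces.

\begin{dfn}[Nice Spaces]
A compact Alexandrov space $X$ is {\em nice} if all of its iterated spaces of directions $\Sigma_xX,\ \Sigma_\xi\Sigma_xX,\ldots$ are homeomorphic to spheres.
\end{dfn}

Nice spaces are topological manifolds. By a theorem of Kapovitch ([Ka1]), noncollapsed limits of closed Riemannian manifolds with a lower curvature bound are nice.

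\begin{thm}\label{alex}
A nice, simply connected Alexandrov space of dimension $n\geq 2$ with curvature $\geq 1$ and diameter $\pi/2$ satisfies (i) or (ii).
\end{thm}

For $B\subset X$ put $B'=\{x\mid dist(x,B)=\pi/2\}$. As in [GG], nonempty sets $A,A'$ with $A''=A$ form a {\em dual pair}. The central step in [GG] produces Riemannian submersions from the normal spheres of one member of a dual pair onto the other. For Alexandrov spaces, Rong and Wang ([RW]) described the case $\dim A+\dim A'=n-1$, but the dual pairs in projective spaces have smaller dimension. We prove the following.

\begin{mlem}\label{main}
Let $X$ be nice, with curvature $\geq 1$ and diameter $\pi/2$. Let $(A,A')$ be a dual pair in which $A$ is not contractible. Then
\begin{description}
\item[(i)] $A$ and $A'$ are closed topological manifolds ($A'$ may be a point), and their spaces of normal directions $N_x$ $(x\in A)$ and $N_q$ $(q\in A')$ are homeomorphic to spheres.
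\item[(ii)] Every normal direction is tangent to a segment joining $A$ and $A'$, and these segments cover $X$.
\item[(iii)] The space $L$ of these segments is a fiber bundle over $A$ with fiber $N_x$. For each $q\in A'$ the endpoint map $N_q\to A$ is a fiber bundle whose fiber is a closed manifold.
\end{description}
\end{mlem}

The proof does not use Rauch comparison. We show instead that a holonomy orbit of segments is homotopically essential, so that it cannot miss any normal direction.

Almost $1/4$-pinched, simply connected manifolds are diffeomorphic to the model spaces ([PT]). Nothing of the kind is true here. Let $S^3$ act orthogonally on $\R^n$, $n\geq 3$, fixing a nonzero vector, and let $\beta:S^{n-1}\to S^3$ be a smooth map with $\beta(qy)=q\beta(y)q^{-1}$. Then $f(y)=\beta(y)y$ is a diffeomorphism of $S^{n-1}$, with inverse $y\mapsto\beta(y)^{-1}y$. We call the twisted sphere $D^n\cup_fD^n$ {\em admissible}. All homotopy $7$-spheres are admissible ([Dn], [DR]), and so is the exotic $8$-sphere ([Sp]). So are the exotic spheres found in infinitely many dimensions in the preprint [Ga2].

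\begin{thm}\label{exotic}
Let $\Sigma^n$ be admissible and let $\delta>0$ be sufficiently small.
\begin{description}
\item[(i)] $\Sigma$ has metrics with $sec\geq 1$ that converge, without collapse, to the spherical suspension of the round sphere $S^{n-1}(\delta)$. Their radii tend to $\pi/2$ and their diameters tend to $\pi$.
\item[(ii)] If $n=2m$, then $CP^m\#\Sigma$ has metrics with $sec\geq 1$ and volume bounded below whose diameters tend to $\pi/2$.
\end{description}
\end{thm}

If $\Sigma^8$ is exotic, then $CP^4\#\Sigma^8$ is not diffeomorphic to $CP^4$ ([Kw]). Thus both alternatives of the Diameter Stability Theorem contain nonstandard manifolds. Part (i) also shows that the sphere theorem of [GS] has no differentiable version, even for diameters close to $\pi$. Moreover, $S^7$ and the exotic $7$-spheres converge without collapse to one and the same space. So the diffeomorphism stability question ([GW], [PW]) has a negative answer.

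Positive curvature on these spheres is not new. It was constructed by He, Liu and Yau ([HLY]) in dimension $7$, and their method was extended in [Ga1] and [DHZ]. Our proof of Theorem \ref{exotic} borrows their idea of combining a connection metric with a warped product and dividing by $S^3$. We use it one dimension lower and in a one parameter family, and this is what gives control of the diameter.

Two natural questions are not settled here. We have not been able to make $\eps$ independent of $v$, and we do not know whether an exotic sphere can have $sec\geq 1$ and $rad\geq\pi/2$.

A {\em segment} is a minimal geodesic parametrized by arc length, a {\em short} map is a $1$-Lipschitz map, and $can$ is the metric of the unit sphere. Coefficients are in $\Z$ unless indicated.

Section 1 describes dual sets infinitesimally, and Section 2 proves the main lemma. Theorem \ref{alex} and the Diameter Stability Theorem are proved in Section 3, and Theorem \ref{exotic} in Section 4. One curvature estimate is left to an appendix.

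\section{Dual Sets in Alexandrov Spaces}

We use the basic theory in [BGP] and the gradient flows of [Pt], together with the following facts about a compact Alexandrov space $Z$ with curvature $\geq 1$ and dimension $j\geq 1$. A point is {\em regular} if its tangent cone is Euclidean.
\begin{description}
\item[(F1)] Every point has a neighborhood homeomorphic to its tangent cone. If $\partial Z\neq\emptyset$, then $Z$ is contractible ([P]; see also [Ka2], [Pt]).
\item[(F2)] If $\partial Z=\emptyset$, then $H_j(Z;\Z_2)\neq 0$. Moreover $H^j(Z)\neq0$, and it is generated by the local class at any regular point ([GP], [Mi]).
\item[(F3)] If $\partial Z\neq\emptyset$, then some tangent cone is a Euclidean half space. Indeed, $\partial Z$ has dimension $j-1$, while the points whose tangent cones do not split off $\R^{j-1}$ form a set of Hausdorff dimension $\leq j-2$ ([BGP]).
\item[(F4)] A hinge for which equality holds in Toponogov's theorem spans an isometrically embedded spherical triangle ([GM]).
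\item[(F5)] Let $B,N\subset Z$ be compact convex sets of positive dimension and without boundary, at distance $\geq\pi/2$. Then $\dim B+\dim N\leq j-1$. If equality holds, then $Z=(Y*Y')/\Gamma$, $B=Y/\Gamma$ and $N=Y'/\Gamma$, where $*$ is the spherical join and $\Gamma$ is a finite group acting effectively and isometrically on each of $Y$ and $Y'$ ([RW], Theorem A).
\item[(F6)] For $q\in Z$ there is a short map $\gexp_q:T_qZ\to Z$ with $\gexp_q(t\dot\gamma(0))=\gamma(t)$ for each segment $\gamma$ from $q$ ([Pt]).
\item[(F7)] The isometry group of $Z$ is a Lie group ([FY]).
\end{description}

If an iterated space of directions of a nice space is a join, then both factors are spheres. To see this, pass repeatedly to spaces of directions at regular points of one factor, until only the other factor is left.

From now until Section 4, $X$ is a nice $n$-dimensional space with curvature $\geq 1$ and diameter $\pi/2$, and $(A,A')$ is a dual pair. Such pairs exist, since we may take $A=\{p\}'$ whenever this set is nonempty. By Toponogov's theorem $A$ and $A'$ are convex. We put $a=\dim A$ and $a'=\dim A'$. For $x\in A$ let
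$$N_x=\{\nu\in\Sigma_xX\mid dist(\nu,\Sigma_xA)\geq\pi/2\},$$
and define $N_q$ for $q\in A'$ in the same way. If $A'=\{q\}$, then $N_q=\Sigma_qX$.

In a Euclidean cone $C(Z)$ write $\langle y,z\rangle=|y||z|\cos\angle(y,z)$. If a short map $Q:C(Z)\to C(Z)$ fixes a subcone $C(B)$ pointwise, then letting $s\to\infty$ in $dist(Qy,sb)^2\leq dist(y,sb)^2$ gives
\begin{equation}\label{inner}
\langle Qy,b\rangle\geq\langle y,b\rangle\qquad\mbox{for all } b\in B.
\end{equation}

\begin{lem}\label{retract}
There is a short retraction $C(X)\to C(A)$, and $A$ is a deformation retract of $X\setminus A'$. The same holds with $A$ and $A'$ interchanged.
\end{lem}
\pf The cone $C(X)$ has curvature $\geq 0$. For $q\in X$ the function $\langle\cdot,q\rangle$ is the negative of a Busemann function, so it is convex. Hence $w=\max_{q\in A'}\langle\cdot,q\rangle$ is convex. It is nonnegative, and its zero set is $C(A)$.

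The gradient flow $\Phi_t$ of $-w$ consists of short maps that fix $C(A)$, and
$$\frac{d}{dt}\,\frac12\, dist(\Phi_ty,z)^2\leq-w(\Phi_ty)\qquad\mbox{for } z\in C(A).$$
Thus $\Phi_ty$ accumulates at a point of $C(A)$. Its distance to that point is nonincreasing, so it converges. By equicontinuity, $\Phi_t$ converges locally uniformly to a short retraction $\Phi_\infty$.

If $y\in X\setminus A'$, then $\langle y,x\rangle>0$ for some $x\in A$. By (\ref{inner}), $\Phi_ty\notin C(A')$ for all $t\in[0,\infty]$. Radial projection to $X$ gives the deformation retraction.\done

\begin{lem}\label{join}
Suppose $a\geq 1$ and $\partial A=\emptyset$. Then $\Sigma_xX=\Sigma_xA*N_x$ for every $x\in A$. Consequently both factors are spheres, and $A$ is a closed topological manifold.
\end{lem}
\pf Write $\Sigma=\Sigma_xX$, $B=\Sigma_xA$, and $N=N_x$. If $a=1$, then $B$ is a pair of antipodal points and $\Sigma$ is the suspension of $N$. So assume $a\geq 2$. Since $A$ is a proper compact subset of the manifold $X$, (F2) gives $a<n$.

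Blowing up $\Phi_\infty$ at $x$ gives a short retraction $\R\times T_xX\to\R\times T_xA$, and hence a short retraction $Q:C(\Sigma)\to C(B)$. By (\ref{inner}), $Q$ does not vanish on $\Sigma\setminus N$. So $B$ is a retract of $\Sigma\setminus N$, and $H_{a-1}(\Sigma\setminus N;\Z_2)\neq 0$ by (F2). As $\Sigma\cong S^{n-1}$, it follows that $N\neq\emptyset$, and Alexander duality gives
$$\tilde H^{j}(N;\Z_2)\neq 0,\qquad\mbox{where } j=n-1-a.$$

The set $N$ contains every segment of length $<\pi$ between two of its points. If $N$ is disconnected, it is therefore a pair of antipodal points, and $j=0$. Then $B$ lies in the equator of the suspension $\Sigma$. It is the whole equator because $H_{n-2}(B;\Z_2)\neq 0$, and we are done.

Otherwise $N$ is convex and not contractible, so $\partial N=\emptyset$ and $\dim N\geq j\geq 1$. By (F5), $\dim N=j$ and $\Sigma=(Y*Y')/\Gamma$. We must show that $\Gamma$ is trivial.

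Let $\nu\in N$ be the image of a regular point of $Y'$ with trivial isotropy. Near $\nu$ the pair $(\Sigma,N)$ is homeomorphic to $(\R^j\times C(Y),\R^j\times\{0\})$, and $Y\cong S^{a-1}$ since $X$ is nice. Under the duality
$$H^j(N)\cong H_a(\Sigma,\Sigma\setminus N)\cong H_{a-1}(\Sigma\setminus N)\cong H_{a-1}(B),$$
the local class at $\nu$ corresponds to the image of $[Y]$ under the quotient map $p:Y\to B$. By (F2) this image generates $H_{a-1}(B)\neq 0$. That group is torsion free because $\dim B=a-1$. So $p$ is an isomorphism on $H_{a-1}$, and $p^*:H^{a-1}(B)\to H^{a-1}(Y)=\Z$ is onto.

On the other hand, $H^{a-1}(B)$ is generated by the local class at a regular point with $|\Gamma|$ preimages. Its pullback is $\pm|\Gamma|$ if $\Gamma$ preserves the orientation of $Y$, and $0$ if not. Hence $|\Gamma|=1$. The last assertion of the lemma follows from (F1).\done

\section{Transporting Segments}

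In this section $A$ is not contractible. By (F1), $a\geq 1$ and $\partial A=\emptyset$, so Lemma \ref{join} applies.

Let $L$ be the space of segments $\gamma:[0,\pi/2]\to X$ from $A$ to $A'$. Geodesics do not branch, so $\gamma$ is determined by its midpoint. In this way we regard $L$ as a compact subset of $X$. Let $L_x$ be the set of segments starting at $x\in A$, and $L^q$ the set of those ending at $q\in A'$. By the first variation formula, their directions form subsets of $N_x$ and $N_q$. We metrize $L_x$ and $L^q$ by the angle. They are compact, by the lower semicontinuity of angles. Their inclusions in $X$ are short, by Toponogov's theorem, and hence are embeddings.

Let $c$ be a segment in $A$ from $x$ to $y$, and let $\gamma\in L_x$ end at $q$. The hinge formed by $c$ and $\gamma$ has angle $\pi/2$, and $dist(y,q)=\pi/2$. By (F4) there is a $\hat\gamma\in L_y\cap L^q$ so that $\gamma$, $c$ and $\hat\gamma$ bound an isometrically embedded spherical triangle. These triangles are also the basic tool of [RW].

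\begin{lem}\label{transport}
The segment $\hat\gamma$ is unique, and $\tau_c:\gamma\mapsto\hat\gamma$ is an isometry of $L_x$ onto $L_y$. Moreover, $dist(\gamma(t),\hat\gamma(t))\leq dist(x,y)$ for all $t$.
\end{lem}
\pf Take two such triangles over $c$, with sides $\gamma_i$ and $\hat\gamma_i$, $i=1,2$. Let $\theta=\angle(\gamma_1,\gamma_2)$ and $z_i=\hat\gamma_i(t)$. The segment from $x$ to $z_i$ in the $i$th triangle has a length $\rho$, and makes an angle $\alpha$ with $c$, that do not depend on $i$. They satisfy $\sin\rho\sin\alpha=\sin t$.

This segment makes the angle $\pi/2-\alpha$ with $\gamma_i$. By Lemma \ref{join}, its direction $\eta_i$ is therefore the point $\cos\alpha\,\dot c(0)+\sin\alpha\,\dot\gamma_i(0)$ of the join. Thus $\cos\angle(\eta_1,\eta_2)=1-\sin^2\alpha\,(1-\cos\theta)$, and hinge comparison at $x$ gives
$$\cos dist(z_1,z_2)\geq 1-\sin^2t\,(1-\cos\theta).$$
Letting $t\to 0$ we get $\angle(\hat\gamma_1,\hat\gamma_2)\leq\theta$. The case $\gamma_1=\gamma_2$ gives uniqueness. Reversing $c$ gives a short inverse of $\tau_c$. The last assertion holds in the model triangle.\done

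By composition we can transport along broken segments in $A$. Fix $x\in A$, and let $H$ be the closure, in the isometry group of $L_x$, of the transports around loops at $x$. This is a compact metrizable group, and it preserves the endpoints of segments in $A'$. For a nonempty, closed, $H$-invariant set $F\subset L_x$, let $K(F)\subset L$ be the union of all transports of $F$.

\begin{lem}\label{fibration}
$K(F)$ is compact, and the map $\Pi:K(F)\to A$, $\Pi(\gamma)=\gamma(0)$, is a Serre fibration with fiber $F$. It is a fiber bundle if $H$ is a Lie group.
\end{lem}
\pf Let $P_y$ be the set of maps $\tau\circ h:L_x\to L_y$, where $h\in H$ and $\tau$ is a transport from $x$ to $y$. Give $P=\bigcup_yP_y$ the topology of uniform convergence of maps into $X$. The group $H$ acts freely on $P$, and its orbits are the sets $P_y$.

Suppose $\phi_i\in P_{y_i}$ and $y_i\to y$. Transporting along segments from $y_i$ to $y$ changes $\phi_i$ by at most $dist(y_i,y)$, and moves it into the compact set $P_y$. So $P$ is compact. It follows that $P/H=A$, and that evaluation identifies $(P\times F)/H$ with $K(F)$.

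If $H$ is a Lie group, then $P\to A$ is a principal bundle by Gleason's theorem ([Gl]), and the lemma follows. In general $H$ is the inverse limit of a sequence of Lie groups. So the orbit map of a free $H$-action on a compact metric space is the inverse limit of a tower of bundles, and is a Serre fibration. This applies to $P\to A$ and to $P\times F\to K(F)$. To lift a homotopy of a cube through $\Pi$, first lift the initial cube to $P\times F$. Then lift the homotopy to $P$, keeping the $F$-coordinate fixed.\done

\begin{lem}\label{essential}
The inclusion $K(F)\subset X\setminus A'$ is not null homotopic.
\end{lem}
\pf Sliding along the segments deforms this inclusion to $\Pi$. So if it is null homotopic, then by Lemma \ref{retract} so is $\Pi:K(F)\to A$. The homotopy fiber of $\Pi$ is then homotopy equivalent to $K(F)\times\Omega A$, and by Lemma \ref{fibration} it is weakly equivalent to $F$. We obtain a map $F\to\Omega A$ that is onto in mod $2$ singular homology.

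Since $\Omega A$ is an ANR, this map extends to an open neighborhood of $F$ in the $n$-manifold $X$. We may assume that the neighborhood has finitely many components. Therefore $\pi_1(A)$ is finite, and $H_i(\Omega A;\Z_2)=0$ for $i>n$. But the universal cover of $A$ is then a closed, simply connected manifold of positive dimension. By Serre's theorem ([Se], Chapter IV), its loop space has nonzero mod $2$ homology in infinitely many degrees. This is a contradiction.\done

\noindent{\em Proof of Main Lemma \ref{main}:} Let $q\in A'$ and $\gamma\in L_x\cap L^q$. Put $K=K(H\gamma)$, which we view as a subset of $N_q$. We claim that
\begin{equation}\label{claim}
K\mbox{ is not contractible in }\Sigma_qX\setminus\Sigma_qA'.
\end{equation}
Suppose it were, and let $D$ be the compact image of a contraction. Under blow up at $q$, the map $\gexp_q$ converges to the identity and $A'$ converges to $T_qA'$. So $\gexp_q(tD)$ misses $A'$ for small $t>0$. On $K$, the map $\xi\mapsto\gexp_q(t\xi)$ sends each segment to its point at distance $t$ from $q$. This contradicts Lemma \ref{essential}, and proves (\ref{claim}).

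Suppose that $\partial A'\neq\emptyset$. By (F3) we can choose $q$ so that $T_qA'$ is a half space. The splitting theorem then gives $\Sigma_qX=S^{a'-2}*\Sigma_0$ and $\Sigma_qA'=S^{a'-2}*\{\xi\}$, where $\Sigma_0$ is a topological sphere and $\xi\in\Sigma_0$. Thus $\Sigma_qX\setminus\Sigma_qA'\simeq\Sigma_0\setminus\{\xi\}$ is contractible, contrary to (\ref{claim}). So either $A'$ is a point, or Lemma \ref{join} applies to it. This proves (i).

A proper subset of the sphere $N_q$ is contractible in $N_q$. Hence (\ref{claim}) gives
\begin{equation}\label{full}
K(H\gamma)=L^q=N_q\qquad\mbox{for all }q\in A'\mbox{ and }\gamma\in L_x\cap L^q.
\end{equation}
A shortest segment from $A'$ to any point of $X\setminus A'$ starts in a normal direction. By (\ref{full}) it is part of a segment in $L$. So these segments cover $X$.

Next let $\nu\in N_x$. Choose $y_i\to x$ so that the directions from $x$ to $y_i$ converge to $\nu$, and put $t_i=dist(x,y_i)$. Write $y_i=\gamma_i(s_i)$ with $\gamma_i\in L_{x_i}$. Then $x_i$ is a point of $A$ nearest to $y_i$. The only point of $T_xA$ nearest to $\nu$ is the vertex, so $dist(x,x_i)=o(t_i)$. Transport $\gamma_i$ along a segment to $\hat\gamma_i\in L_x$. Then $dist(\hat\gamma_i(s_i),y_i)=o(t_i)$, so the directions of the $\hat\gamma_i$ converge to $\nu$. Since $L_x$ is compact, $L_x=N_x$. This proves (ii).

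Now $H$ is a closed group of isometries of $N_x$, so it is a Lie group by (F7). (If $\dim N_x=0$, it is finite.) Apply Lemma \ref{fibration} with $F=L_x$ and with $F=H\gamma$. By (\ref{full}), this gives the two bundles in (iii). The fiber $H\gamma$ is a homogeneous space of $H$, so it is a closed manifold.\done

\section{Assembling the Sphere Bundles}

\noindent{\em Proof of Theorem \ref{alex}:} Let $X$ be simply connected. If $A$ and $A'$ are both contractible, then by duality and Lemma \ref{retract},
$$H^i(X,A)\cong H_{n-i}(X\setminus A)\cong H_{n-i}(A')=0\qquad\mbox{for } i<n.$$
So $X$ is a homotopy sphere. It is homeomorphic to $S^n$ by the solution of the Poincar\'e conjecture in all dimensions.

We may thus assume that $A$ is not contractible. By the main lemma, $X$ is the double mapping cylinder of $A\leftarrow L\to A'$. The fiber $F=L_x\cap L^q$ of $N_q\to A$ has dimension
$$d=n-1-a-a'.$$
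Let $X_q\subset X$ be the union of the segments in $L^q$. It is the mapping cone of $N_q\to A$.

\smallskip
{\em Case 1: $A'$ is a point.} Then $X=X_q$ and $F=N_x\cong S^d$. If $d=0$, then $N_q\to A$ is a connected double cover and $\pi_1(X)=\Z_2$, which is excluded. So $d\geq 1$, and $A$ is simply connected.

\smallskip
{\em Case 2: $a'\geq 1$.} Now the main lemma also applies with $A$ and $A'$ interchanged. The fiber of $L\to A$ is a sphere of dimension $a'+d$. If $a'+d\geq 2$, then van Kampen's theorem gives $\pi_1(A')\cong\pi_1(X)=1$. Likewise $\pi_1(A)=1$ if $a+d\geq 2$.

Suppose $d=0$. If $a=a'=1$, then $n=3$ and $X$ is a sphere. If, say, $a'\geq 2$, then the covering $N_x\to A'$ is trivial and $F$ is a point. Then $A\cong N_q$ and $A'\cong N_x$ are spheres, $L=A\times A'$, and $X\cong A*A'$ is a sphere.

Suppose $d\geq 1$. Then $A$ and $A'$ are simply connected, and $F$ is connected. Browder's theorem ([Bw], Theorem 5.1) says that if a sphere fibers over a base other than a point, with a connected fiber of positive dimension, and both have the homotopy type of finite polyhedra, then the fiber is homotopy equivalent to $S^1$, $S^3$ or $S^7$. Thus $F\simeq S^d$.

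\smallskip
In all remaining cases, then, the sphere $N_q$ fibers over the simply connected manifold $A$ with fiber $F\simeq S^{k-1}$, where $k=d+1\geq 2$. The Gysin sequence gives $H^*(A)=\Z[e]/(e^{l+1})$, where $e$ is the Euler class and $a=kl$. The Thom isomorphism then gives
$$H^*(X_q)=\Z[u]/(u^{l+2}),\qquad\deg u=k.$$
This determines the ring of $X$ in Case 1.

In Case 2 we also have $H^*(A')=\Z[e']/(e'^{\,l'+1})$ with $a'=kl'$. The Thom class $U\in H^{a+k}(X,A)$ of $L\to A'$ gives $H^i(X,A)\cong H^{i-a-k}(A')$. So $H^i(X)$ is $\Z$ for $i=0,k,2k,\ldots,n$, and is zero otherwise. A generator $u$ of $H^k(X)$ restricts to generators of $H^k(A)$, $H^k(A')$ and $H^k(X_q)$. Therefore $u^i$ generates $H^{ki}(X)$ for $i\leq l+1$, as one sees by restricting to $X_q$. In particular $u^{l+1}$ is, up to sign, the image of $U$. By the Thom isomorphism, $u^{l+1+i}$ is then a generator for all $i\leq l'$.

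In both cases $H^*(X)=\Z[u]/(u^{m+1})$ with $m\geq 2$. By Adams' theorem ([Ad]), $k\in\{2,4,8\}$. If $k=8$, then $m=2$ ([Ha], Section 4.L). If $k=2$, the map $X\to CP^\infty$ that classifies $u$ deforms into $CP^m$. There it induces an isomorphism in cohomology, so it is a homotopy equivalence.\done

\noindent{\em Proof of the Diameter Stability Theorem:} Suppose that the theorem fails for some $n$ and $v$, and take counterexamples $M_i$ with $diam\ M_i\geq\pi/2-1/i$. By [GS], $diam\ M_i\leq\pi/2$. A subsequence converges to an Alexandrov space $X$ with curvature $\geq 1$ and diameter $\pi/2$. The volume bound implies that $\dim X=n$, so $X$ is nice ([Ka1]). By Perelman's stability theorem ([P], [Ka2]), $M_i$ is homeomorphic to $X$ for large $i$. This contradicts Theorem \ref{alex}.\done

\section{Twisting Thin Cones}

Call two positively curved metrics on a sphere {\em isotopic} if they are joined by a smooth path of positively curved metrics. We first show that the gluing map of an admissible sphere preserves the isotopy class of $can$. Then we use the isotopy to smooth a thin cone in an exotic way.

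\begin{prop}\label{isotopy}
If $f(y)=\beta(y)y$ is as in the definition of an admissible sphere, then $f^*can$ is isotopic to $can$.
\end{prop}
\pf Write $\R^n=V\oplus\R$, with $S^3$ acting trivially on $\R$. For small $\eps>0$ put $\mu=\eps^{3/2}$, and consider
$$B=\Big\{(x,z)\in V\oplus\R\ \Big|\ z\geq 0,\ \ |x|^2=\frac{z}{1+z}-\mu z\Big\}.$$
The right side of the equation is strictly concave in $z$. So $B$ is a closed hypersurface of revolution with positive definite second fundamental form $II$. On $B$ we have $|x|\leq 1$ and $0\leq\mu z\leq 1$. We identify $B$ with $S^{n-1}$ by the Gauss map, which is equivariant.

Let $\alpha$ be the angle between the outer normal and $-\partial_z$. Let $\kappa_1$ be the principal curvature along the meridians, and $\kappa_2=\sin\alpha/|x|$ the other one. Along a meridian, $2|x|\cot\alpha=d|x|^2/dz\geq-\mu$. Thus
\begin{equation}\label{hess}
\Hess z=\cos\alpha\cdot II\qquad\mbox{and}\qquad-\cos\alpha\leq\mu\kappa_2/2.
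\end{equation}
As $\eps\to 0$, the metric, the function $z$, and $II$ converge smoothly on the cap $D=\{\alpha\leq\pi/3\}$, and the limit of $II$ is positive definite.

We may assume that $\beta$ is constant outside $D$. Indeed, we can precompose $\beta$ with an equivariant map that collapses the complement of $D$ to the pole and is equivariantly homotopic to the identity. This changes $f$ by an isotopy.

On $B\times S^3$ let $\vartheta=dg\,g^{-1}$. The action $q(y,g)=(qy,qg)$ is free, with quotient map $(y,g)\mapsto g^{-1}y\in S^{n-1}$. Consider the invariant metrics
$$G_{s,t}=g_B+r^2\,|\vartheta+t\,\beta^{-1}d\beta|^2,\qquad r=\eps(2-s\mu z),\qquad s,t\in[0,1],$$
and let $g_{s,t}$ be the quotient metrics. Note that $\eps\leq r\leq 2\eps$ and $|\nabla r|\leq\eps\mu$.

\smallskip
{\em Step 1: For small $\eps$, $G_{s,0}$ is positively curved on all planes orthogonal to the orbits.} The metric $G_{s,0}$ is a warped product. Let $X,Y$ be tangent to $B$, and let $U,W$ be tangent to $S^3$, with components $U_i,W_i$ in the orthonormal coframe $r\vartheta^i$. The unnormalized curvature of the plane spanned by $X+U$ and $Y+W$ is
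\begin{equation}\label{warp}
R_B(X,Y,Y,X)-\frac1r\sum_i\Hess r(Z_i,Z_i)+\frac{1-|\nabla r|^2}{r^2}\,|U\wedge W|^2,
\end{equation}
where $Z_i=W_iX-U_iY$.

Let $K_1,K_2,K_3$ be the action fields on $B$. They are orthogonal to the meridians, and $\sum|K_i|^2\leq\Lambda$ for a constant $\Lambda$ that depends only on the representation. Orthogonality to the orbits means that $rU_i=-\langle X,K_i\rangle$ and $rW_i=-\langle Y,K_i\rangle$. Hence $X$ and $Y$ are independent, and
$$rZ_i=\langle X,K_i\rangle Y-\langle Y,K_i\rangle X.$$
At the poles $Z_i=0$. Elsewhere we may assume that $Y$ is orthogonal to the unit meridian vector $T$, and that $X=bT+X_0$ with $X_0\perp T,Y$. Then
\begin{align*}
\kappa_2\,II(rZ_i,rZ_i)&=\kappa_1\kappa_2b^2\langle Y,K_i\rangle^2+\kappa_2^2\big(\langle X_0,K_i\rangle^2|Y|^2+\langle Y,K_i\rangle^2|X_0|^2\big)\\
&\leq|K_i|^2\big(\kappa_1\kappa_2b^2+\kappa_2^2|X_0|^2\big)|Y|^2=|K_i|^2R_B(X,Y,Y,X).
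\end{align*}
By (\ref{hess}), $\Hess r\leq\frac12\eps\mu^2\kappa_2\,II$. So (\ref{warp}) is at least
$$\Big(1-\frac{\Lambda\mu^2}{2\eps^2}\Big)R_B(X,Y,Y,X)=\Big(1-\frac{\Lambda\eps}{2}\Big)R_B(X,Y,Y,X)>0.$$

{\em Step 2: For small $\eps$, all the metrics $G_{1,t}$ are positively curved on $D\times S^3$.} This is proved in the appendix.

\smallskip
Outside $D\times S^3$ we have $G_{1,t}=G_{1,0}$. So by O'Neill's formula all the metrics $g_{s,0}$ and $g_{1,t}$ are positively curved.

The metric $g_{0,0}$ is a Cheeger deformation of $g_B$. Letting the constant radius of $S^3$ tend to infinity gives an isotopy from it to $g_B$. Minkowski combinations of $B$ with the unit sphere give an isotopy from $g_B$ to $can$. Hence $g_{1,0}$ and $g_{1,1}$ are both isotopic to $can$.

Finally, the map $(y,g)\mapsto(y,\beta(y)g)$ commutes with the action and pulls $G_{1,0}$ back to $G_{1,1}$. It induces $f^{-1}$ on the quotient. Thus $f^*g_{1,1}=g_{1,0}$, and the proposition follows.\done

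In the next lemma the cross section of a cone changes slowly on a logarithmic scale. This device is familiar from constructions with lower Ricci curvature bounds (cf.\ [CN]).

\begin{lem}\label{cone}
Let $f$ be a diffeomorphism of $S^{n-1}$ for which $f^*can$ is isotopic to $can$. There is a $\delta_0>0$ with the following property. Let $g=dt^2+t^2k_t$ be a metric on $(0,t_0)\times S^{n-1}$ with $sec\geq 1$, where $k_t$ extends to a smooth even family with $k_0=\delta^2can$ and $\delta\leq\delta_0$. Given $\eta>0$ and any sufficiently small $\rho>0$, we can replace $\{t\leq 3\rho\}$ by a disk of diameter $O(\rho)$, attached by $f$, to obtain a smooth metric with $sec\geq 1-2\eta$.
\end{lem}
\pf For a metric $dt^2+g_t$, let $S=\frac12g_t^{-1}\partial_tg_t$. Every $2$-plane has an orthonormal basis $\{b\,\partial_t+cX,\,Y\}$, where $X,Y$ are orthonormal and tangent to a level set. By the Riccati, Gauss and Codazzi equations, its curvature is at least
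\begin{equation}\label{level}
-b^2\langle(S'+S^2)Y,Y\rangle-4|bc|\,|\nabla^{g_t}S|+c^2\big(sec_{g_t}(X,Y)-\det S|_{X\wedge Y}\big).
\end{equation}

{\em The twisted disk.} Let $h_\tau$, $\tau\in[0,1]$, be an isotopy from $f^*can$ to $can$ that is constant near the ends and has $sec\geq\kappa>0$. For small $\lambda,\omega>0$ put
$$g_t=\varphi(t)^2\,h_{\lambda\log t},\qquad\varphi(t)=\omega\sqrt t,\qquad 1\leq t\leq e^{1/\lambda}.$$
Then $S=\frac1{2t}(I+O(\lambda))$, $-(S'+S^2)=\frac1{4t^2}(I+O(\lambda))$, and $|\nabla^{g_t}S|=O(\lambda/t\varphi)$. Since $\varphi\leq\omega t$, for small $\lambda$ and $\omega$ the expression (\ref{level}) is at least
$$\frac{b^2}{8t^2}-\frac{C\lambda|bc|}{t\varphi}+\frac{\kappa c^2}{2\varphi^2}>0.$$
Near $t=1$ the metric is $dt^2+\varphi^2f^*can$, with $\varphi''<0$ and $0<\varphi'<1$. Extending $\varphi$ concavely to the left, we close it off with a rotationally symmetric cap of positive curvature. The result is a positively curved disk $\Delta$, attached by $f$, whose boundary collar is $dt^2+\varphi^2can$. Let $2\delta_0<1$ be the value of $\varphi'$ on $\partial\Delta$.

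\smallskip
{\em The transition.} Choose a smooth function $\psi$ on $[1/2,\infty)$, $C^1$-close to the identity, with $\psi(u)=u$ for $u\geq 3$ and $\psi''<0$ on $[1/2,3)$. Choose a cutoff $\chi$ that is $0$ for $u\leq 1$ and $1$ for $u\geq 2$. For $t\geq\rho/2$, replace $g$ by
$$dt^2+\phi(t)^2\tilde k_t,\qquad\phi(t)=\rho\,\psi(t/\rho),\qquad\tilde k_t=k_0+\chi(t/\rho)(k_t-k_0).$$
This is $g$ for $t\geq 3\rho$. On $[\rho/2,3\rho]$ we have $S=(\phi'/\phi)I+E$, where $E$ and its derivatives along $S^{n-1}$ are $O(\rho)$, and $E'=O(1)$. So $|\nabla^{g_t}S|=O(1)$. Since $\delta\psi'<1$, the coefficient of $c^2$ in (\ref{level}) is at least $c_0/\rho^2$ for some $c_0>0$. Also,
$$-(S'+S^2)=-(\phi''/\phi)I-2(\phi'/\phi)E-E'-E^2.$$
On $[\rho/2,2\rho]$ the first term has order $\rho^{-2}$ and dominates the others. On $[2\rho,3\rho]$ the right side differs from the corresponding operator for $g$, which is $\geq I$, by
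$$-(\phi''/\phi)I-2(\phi'/\phi-1/t)E\ \geq\ -C\,\|\psi-id\|_{C^1}\,I.$$
Here $C$ does not depend on $\rho$. Fix $\psi$ so that $C\|\psi-id\|_{C^1}\leq\eta$. Then (\ref{level}) is at least $(1-\eta)b^2-C'|bc|+c_0c^2/\rho^2$, which is $\geq 1-2\eta$ for small $\rho$.

The region $\rho/2\leq t\leq\rho$ is the fixed annulus $du^2+\delta^2\psi(u)^2can$, scaled by $\rho$. Its slope $\delta\psi'$ is positive and less than $2\delta_0$. So we can join this annulus to a small scaled copy of $\Delta$ by a strictly concave warping function. This fills it in with a fixed, positively curved disk. After scaling by a small $\rho$, that disk has $sec\geq 1$.\done

\noindent{\em Proof of Theorem \ref{exotic}:} (i) The suspension of $S^{n-1}(\delta)$ has the metric $dt^2+\delta^2\sin^2t\ can$, $0\leq t\leq\pi$. For $\delta<1/2$ it has curvature $\geq1$, diameter $\pi$ and radius $\pi/2$. By Proposition \ref{isotopy} we can apply Lemma \ref{cone} with $f$ at one vertex, and with the identity at the other. This produces metrics on $\Sigma$. Now let $\eta,\rho\to 0$, and rescale by factors tending to $1$ so that $sec\geq 1$.

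(ii) On $(0,\pi/2]\times S^1\times S^{2m-1}$, with the circle collapsed at $t=\pi/2$, the metric
$$dt^2+\cos^2t\,d\theta^2+\delta^2\sin^2t\ can$$
is smooth and has $sec\geq 1$. Its quotient by the diagonal circle action is a metric with $sec\geq 1$ on the complement of a point in $CP^m$. It has the form $dt^2+t^2k_t$, with
$$k_t=\delta^2\,\frac{\sin^2t}{t^2}\Big(can_{\mathcal H}+\frac{can_{\mathcal V}}{1+\delta^2\tan^2t}\Big),$$
where $\mathcal H$ and $\mathcal V$ are the horizontal and vertical spaces of the Hopf fibration. Lemma \ref{cone}, applied to $f$ or to $f^{-1}$ according to orientation, gives metrics on $CP^m\#\Sigma$. After rescaling as before, their volumes stay bounded below and their diameters are at least $\pi/2-o(1)$. By [GS] the diameters are at most $\pi/2$.\done

\section*{Appendix}

Here we prove Step 2 of Proposition \ref{isotopy}. The estimate is a variant of Proposition 3.1 in [HLY]. All constants are independent of $\eps$, of $t$, and of the point $y_0\in D$ at which we compute.

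Put $G=G_{1,0}$, and call vectors tangent to $B$ horizontal and vectors tangent to $S^3$ vertical. For $\sigma=E\wedge E'$, let $\sigma_1$, $\sigma_2$, $\sigma_3$ be the horizontal, mixed and vertical parts of $\sigma$. On $D$ we have $sec_B\geq c$ and, by (\ref{hess}), $-\Hess r/r\geq c\mu$, for some $c>0$. So (\ref{warp}) gives
\begin{equation}\label{flat}
R_G(\sigma,\sigma)\geq c\,\big(|\sigma_1|^2+\mu|\sigma_2|^2+\eps^{-2}|\sigma_3|^2\big).
\end{equation}

We change $G_{1,t}$ by a local gauge transformation $(y,g)\mapsto(y,u(y)g)$ to the radial gauge at $y_0$. It then has the form $g_B+r^2|\vartheta+\mathcal A|^2$, where $\mathcal A(y_0)=0$, $\nabla\mathcal A(y_0)$ is skew, and the first two derivatives of $\mathcal A$ are bounded. With $a^i=r\mathcal A^i$ and $e^i=r\vartheta^i$, this metric is $G+h$, where
$$h=\sum_i\big(a^i\otimes e^i+e^i\otimes a^i+a^i\otimes a^i\big).$$
The connection $\nabla$ of $G$ differs from a product connection by terms of size $|\nabla r|/r=O(\mu)$. Hence, at points over $y_0$:
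\begin{description}
\item[(i)] $a^i=0$, and $\nabla a^i$ is a horizontal $2$-form of size $O(\eps)$.
\item[(ii)] $\nabla^2a^i$ is a horizontal tensor of size $O(\eps)$, plus $O(\eps\mu)$.
\item[(iii)] $\nabla e^i$ is a vertical $2$-form of size $O(1/\eps)$, plus $O(\mu)$. It is skew to this order because $\vartheta^i$ is dual to a Killing field of $S^3$.
\end{description}
Thus $h=0$, $\nabla h=O(\eps)$, and $\nabla^2h=T_1+T_2+O(\eps^2)$. Here $T_1=O(\eps)$, and each of its nonzero components has exactly one vertical index. The tensor $T_2=O(1)$ is a sum of products of a horizontal $2$-form with a vertical $2$-form, with permuted indices.

At a point where $h=0$, the coordinate formula for curvature gives
\begin{align*}
R_{G+h}(\sigma,\sigma)=R_G(\sigma,\sigma)&+\nabla^2_{E,E'}h(E,E')-\tfrac12\nabla^2_{E,E}h(E',E')\\
&-\tfrac12\nabla^2_{E',E'}h(E,E)+O\big(|\nabla h|^2|\sigma|^2\big).
\end{align*}
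The terms linear in $\nabla^2h$ form a quadratic form in $\sigma$. The part coming from $T_1$ pairs only $\sigma_1$ with $\sigma_2$. Each nonzero term coming from $T_2$ is a horizontal $2$-form evaluated on $(E,E')$, times a vertical $2$-form evaluated on $(E,E')$. Therefore
$$R_{G+h}(\sigma,\sigma)\geq R_G(\sigma,\sigma)-C\big(\eps|\sigma_1||\sigma_2|+|\sigma_1||\sigma_3|+\eps^2|\sigma|^2\big).$$
Combining this with (\ref{flat}) and the inequality between the arithmetic and geometric means, we get
$$R_{G+h}(\sigma,\sigma)\geq\Big(\frac c2-C'\eps^2\Big)|\sigma_1|^2+(c\mu-C'\eps^2)|\sigma_2|^2+(c\,\eps^{-2}-C')|\sigma_3|^2.$$
Since $\mu=\eps^{3/2}$, all three coefficients are positive for small $\eps$.\done

\end{document}
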